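\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\Mt}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Minimal partitions with many cells]
{Spectral minimal partitions with many cells\\
have uniform geometry and satisfy Yau's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove estimates for spectral minimal $k$-partitions of a smooth domain in
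$\R^d$ that are uniform in $k$ at the scale $k^{-1/d}$. The interface has
measure comparable to $k^{1/d}$, which is the analogue of Yau's nodal
conjecture. Every cell contains a ball of radius $ck^{-1/d}$, and every such
ball in the domain meets a bounded number of cells. This holds in all
dimensions, for the maximum of the eigenvalues and for their $p$-means. For the
maximum we deduce a Weyl law and equidistribution of the cells at all scales,
both with an error of surface order. In the plane we show that there are at
least $0.85k$ triple junctions when $k$ is large. The main step is a doubling
estimate for the balanced ground states. It follows from a Liouville theorem:
exponential growth would turn the cells into parallel tubes, and tubes waste
room.
\end{abstract}

\maketitle

\section{Introduction}

Minimal partitions have been identified exactly in only a few cases, most
recently for three cells in the disc by Sundqvist~\cite{Sundqvist}. For many
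cells, the hexagonal conjecture predicts a honeycomb. Even the coarse features
of that picture do not follow from the existing regularity theory, whose
constants depend on the number of cells. We establish such features in every
dimension. We do not prove the hexagonal conjecture itself.

\subsection{The partition problem and the main statements}

Let $d\ge2$, and let $M$ be a bounded connected open subset of $\R^d$ with
$C^\infty$ boundary, or a flat $d$-dimensional torus. A $k$-partition consists
of $k$ disjoint, nonempty, connected open sets $D_i\subset M$, its
\emph{cells}. Let $\lambda_i$ be the first Dirichlet eigenvalue of $D_i$, and
let $\phi_i\ge0$ be the $L^2$-normalized ground state, extended by zero. For
$1\le p\le\infty$, the partition is \emph{$p$-minimal} if it minimizes the
$\ell^p$ norm of $(\lambda_1,\dots,\lambda_k)$. We write $\LL_k(M)$ for the
infimum of $\max_i\lambda_i$.

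The ground states of a $p$-minimal partition are continuous, and we always use
the representative $D_i=\{\phi_i>0\}$. Its \emph{interface} is
$\Gamma=M\setminus\bigcup_iD_i$.

\begin{theorem}\label{thm:main}
Let $1\le p\le\infty$. There are $C$ and $k_0$, depending only on $M$ and $p$,
such that every $p$-minimal $k$-partition with $k\ge k_0$ has the following
properties, where $h=k^{-1/d}$.
\begin{enumerate}
\item\label{it:finite} Every ball of radius $h$ meets at most $C$ cells.
\item\label{it:ball} For every $x\in D_i$, the set $D_i\cap B_h(x)$ contains a
ball of radius $h/C$.
\item\label{it:yau} For $x\in\overline M$ and $Ch\le r\le\diam M$,
\[
 C^{-1}k^{1/d}r^d\le\Hd\bigl(\Gamma\cap B_r(x)\bigr)\le Ck^{1/d}r^d .
\]
\item\label{it:diam} If $p<\infty$, every cell has diameter at most $Ch$ and
touches at most $C$ other cells. If $p=\infty$, the mean diameter of the cells
is at most $Ch$.
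\end{enumerate}
\end{theorem}

All $\lambda_i$ are comparable to $k^{2/d}$. For $p=\infty$,
item~\ref{it:yau} therefore gives $\Hd(\Gamma)\asymp\sqrt{\LL_k(M)}$, the
estimate that Yau conjectured for nodal sets. We leave open whether, for
$p=\infty$, the diameter bound holds for each cell.

The ground states have multiples $u_i=a_i\phi_i$ whose gradients agree in
modulus across the interface; see Section~\ref{sec:conditions}. The geometric
statements come from the following estimate for these balanced states.

\begin{theorem}\label{thm:doubling}
In the setting of Theorem~\ref{thm:main}, the function $U=\sum_iu_i$ satisfies
\[
 \sup_{B_{2r}(x)}U\le C\sup_{B_r(x)}U,
 \qquad x\in\overline M,\quad 0<r\le h .
\]
\end{theorem}

\subsection{Counting cells and junctions}

The next two results concern $p=\infty$. For a bounded open set
$O\subset\R^d$, let $\NN(O,\lambda)$ be the largest number of disjoint
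connected open subsets of $O$ with first eigenvalue at most $\lambda$. Let
$\partial_\lambda O$ be the set of points of $\R^d$ at distance less than
$\lambda^{-1/2}$ from $\partial O$.

\begin{theorem}\label{thm:weyl}
There are positive constants $\varrho$ and $C$, depending only on $d$, such that
\begin{equation}\label{eq:weyl}
 \bigl|\NN(O,\lambda)-\varrho\,\lambda^{d/2}|O|\bigr|
 \le C\lambda^{d/2}|\partial_\lambda O|
\end{equation}
for every bounded open $O$ and every $\lambda>0$. In particular, every bounded
Lipschitz domain $\Omega$ satisfies
\[
 \LL_k(\Omega)=\Bigl(\frac{k}{\varrho|\Omega|}\Bigr)^{2/d}+O(k^{1/d}).
\]
Let $M$ be a smooth domain, $k\ge k_0$, $\lambda=\LL_k(M)$, and $O\subset M$
open. For every $\infty$-minimal $k$-partition, \eqref{eq:weyl} remains true,
with $C=C(M)$, when $\NN(O,\lambda)$ is replaced by the number of cells
contained in $O$, or by the number of cells meeting $O$.
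\end{theorem}

In the plane, the hexagonal conjecture asserts that $1/\varrho$ equals
$\lambda_{\mathrm{hex}}=18.590\ldots$, the first eigenvalue of the regular
hexagon of unit area. A honeycomb has two triple junctions per cell, which is
asymptotically the most that Euler's formula allows.

\begin{theorem}\label{thm:triple}
Let $M\subset\R^2$ be a smooth domain. The number $T$ of triple junctions of an
$\infty$-minimal $k$-partition satisfies
\[
 \frac\pi2(4-\pi)\,T\ge2\pi^2k-|M|\,\LL_k(M)-C(M)\sqrt k .
\]
In particular, $T\ge0.85k$ for all large $k$.
\end{theorem}

\subsection{The idea of the proof}

The main difficulty occurs for $p=\infty$. The factors $a_i$ are then Lagrange
multipliers, and nothing obvious keeps them from varying rapidly from one cell
to the next. Cutting and pasting is also restricted, since the maximum does not
allow a small loss in one cell to be offset by a gain in another. We therefore
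use a competitor that removes whole cells. It shows that a region with room for
$m$ balls of a fixed size must meet at least $m$ cells.

Rescale so that $h=1$. If doubling fails near $x$, then $Ue^{-\dist(x,\cdot)}$
attains its maximum far from $x$. A limit at the maximum point is an entire
solution bounded by $e^{x_1}$. The stationarity identity shows that suitable
translates of it converge to a function $e^{x_1}g(x_2,\dots,x_d)$. The cells of
this function are cylinders, so an infinite tube meets only finitely many of
them, which is a contradiction. Taking these limits requires a compactness
theorem in which the number of cells is not bounded in advance.

\subsection{Background}

Existence and regularity for fixed $k$ are due to Conti, Terracini, and
Verzini~\cite{CTVfucik,CTVseg}, Caffarelli and Lin~\cite{CL}, Helffer,
Hoffmann-Ostenhof, and Terracini~\cite{HHT}, and Tavares and
Terracini~\cite{TT}. The hexagonal conjecture of van den Berg and of Caffarelli
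and Lin is reviewed in~\cite{HH}. For convex cells see~\cite{BFVV}, and for the
related polygonal Faber--Krahn inequality see the preprint~\cite{Li}.

For unrestricted cells and large $k$, B\'erard and Helffer~\cite{BH} proved
lower bounds of order $\sqrt k$ for the length of the interface in dimension
two. To our knowledge, a matching upper bound was not known in any dimension.
Helffer~\cite{Helffer} proved that the number of junctions of odd valence is
asymptotically at least $c_0k$, with $c_0\approx0.014$; see also~\cite{HH}. Geng
and Lin~\cite{GengLin} proved that the normalized energy converges for $p=1$.
The work closest to Theorem~\ref{thm:weyl} is the preprint of Cen~\cite{Cen} on
boundary remainders for planar spectral partitions. It uses the regularity
theory only for a fixed number of phases.

For nodal sets, Donnelly and Fefferman~\cite{DF} proved Yau's conjecture for
analytic metrics by holomorphic extension. This is not available for $U$, which
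branches at the junctions. For smooth metrics, Logunov~\cite{Logunov} proved a
polynomial upper bound. Recent preprints~\cite{OpenAI} prove the sharp bound on
surfaces and give counterexamples in higher dimensions. Our proof relies on
minimality, and not only on the Euler--Lagrange equations.

Several tools are borrowed. The frequency computation for Lipschitz coefficients
goes back to Garofalo and Lin~\cite{GL}. Small phases were removed by
Sun~\cite{Sun} for harmonic maps to trees, and by the clean-up lemma
of~\cite{CKL}. The covering iteration is that of Han, Hardt, and Lin~\cite{HHL}.
Equidistribution with surface-order error is modeled on the theorem of Alberti,
Choksi, and Otto~\cite{ACO} for a different energy. Section~\ref{sec:triple}
uses the contact-set argument of Alexandrov, Bakelman, and Pucci
(see~\cite{Cabre}) and a subharmonicity property of the kind found by
Dong~\cite{Dong}.

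\subsection{Organization}

Section~\ref{sec:conditions} collects the consequences of minimality, and
Section~\ref{sec:compact} proves compactness. Section~\ref{sec:liouville}
contains the Liouville theorem and the proof of Theorem~\ref{thm:doubling}.
Sections~\ref{sec:geometry}, \ref{sec:weyl}, and~\ref{sec:triple} prove
Theorems~\ref{thm:main}, \ref{thm:weyl}, and~\ref{thm:triple}.

\section{Consequences of minimality}\label{sec:conditions}

\subsection{The known optimality conditions}

Let $(u_i)$ be nonnegative $H^1_{\mathrm{loc}}$ functions on an open subset of
$\R^d$, with $u_iu_j=0$ for $i\ne j$. Given a symmetric matrix field $A$, a
function $\rho$, and numbers $\lambda_i\ge0$, set
\[
 e_i(\eta)=\int\bigl(A\nabla u_i\cdot\nabla\eta-\lambda_i\rho u_i\eta\bigr).
\]
We consider the inequalities
\begin{equation}\label{eq:S}
 \sum_{j\ne i}e_j(\eta)\le e_i(\eta)\le0
\end{equation}
for all $i$ and all compactly supported Lipschitz functions $\eta\ge0$. The
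\emph{Euclidean} case is $A=I$, $\rho=1$. The sets $\{u_i>0\}$ are called
\emph{phases}.

\begin{theorem}[{\cite[Section~8]{CTVseg}, \cite[Theorem~1.1 and
Section~8]{TT}}]\label{thm:reg}
Let a finite family, not identically zero, satisfy the Euclidean
inequalities~\eqref{eq:S} in a connected open set. Then each $u_i$ is locally
Lipschitz. Outside a relatively closed set $\Sigma$ of Hausdorff dimension at
most $d-2$, the common zero set is a $C^1$ hypersurface, on which
$|\nabla\sum_iu_i|$ has the same nonzero limit from both sides.
\end{theorem}

The two sides of this hypersurface belong to different phases, since
otherwise~\eqref{eq:S} would contradict the strong maximum principle. If these
are the phases $i$ and $j$, then locally $w=u_i-u_j$ solves
$-\Delta w=\lambda_iw_+-\lambda_jw_-$. Thus $w$ is $C^2$, with nonzero gradient.

\begin{theorem}[{\cite{CTVfucik}, \cite[Section~3]{HHT}}]\label{thm:EL}
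For every $k$ and $p$, a $p$-minimal $k$-partition exists. For each such
partition there are $a_i>0$ such that the functions $u_i=a_i\phi_i$ satisfy the
Euclidean inequalities~\eqref{eq:S} in $M$. If $p<\infty$, one can take
$a_i^2=\lambda_i^{p-1}$. If $p=\infty$, then $\lambda_i=\LL_k(M)$ for all $i$.
\end{theorem}

For $p=\infty$, \cite[Theorem~3.4]{HHT} provides multipliers $a_i\ge0$, not all
zero, with $\LL_k$ in place of $\lambda_i$. By Theorem~\ref{thm:reg} the common
zero set has empty interior. Hence no $a_i$ vanishes, and~\eqref{eq:S} in $D_i$
gives $\lambda_i=\LL_k$.

\subsection{Two competitors}

From now on $k$ is large. Unless stated otherwise, constants depend only on $M$
and $p$. For Lipschitz $f$ we have
\begin{equation}\label{eq:IMS}
 \int|\nabla(f\phi_i)|^2=\lambda_i\int f^2\phi_i^2+\int|\nabla f|^2\phi_i^2 .
\end{equation}
If a competing cell is disconnected, we replace it by a component with the same
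first eigenvalue.

\begin{lemma}\label{lem:comparable}
Every $p$-minimal partition satisfies $ck^{2/d}\le\lambda_i\le Ck^{2/d}$.
\end{lemma}

\begin{proof}
Order the cells so that $\lambda_1\le\dots\le\lambda_k$. Comparison with $k$
equal balls gives $\lambda_1\le Ck^{2/d}$. The min--max principle and Weyl's law
give $\lambda_k\ge ck^{2/d}$. It remains to show that
$\lambda_k\le C(\lambda_1+1)$, and we may assume $p<\infty$.

Choose $\zeta$ with $2\sqrt{\lambda_1}\le|\zeta|\le2\sqrt{\lambda_1}+C$ such
that $f=\sin(\zeta\cdot x+t)$ is well defined on $M$. Integration by parts gives
$\int f^2\phi_1^2\ge\frac12-\frac12\sqrt{\lambda_1}/|\zeta|\ge\frac14$. By
continuity, we can choose $t$ so that $f_+\phi_1$ and $f_-\phi_1$ have the same
norm. By~\eqref{eq:IMS}, both have Rayleigh quotient at most
$\lambda_1+8|\zeta|^2$. Their positivity sets can replace $D_1$ and $D_k$, so
$\lambda_k^p\le2(\lambda_1+8|\zeta|^2)^p$.
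\end{proof}

Until the end of Section~\ref{sec:geometry} we dilate $M$ by the factor
$k^{1/d}$ and keep the same notation. Then $h=1$ and
$c\le\lambda_i\le\Lambda$ for a constant $\Lambda$. Fix a constant $R_0$ such
that a ball of radius $R_0$ has first eigenvalue smaller than this lower
bound $c$.

\begin{lemma}\label{lem:room}
The union of $m$ disjoint balls of radius $R_0$ contained in $M$ meets at least
$m$ cells.
\end{lemma}

\begin{proof}
Suppose that it meets only $m'<m$ cells. Then $m'\ge1$, because $\Gamma$ has
empty interior. Replace these cells by $m'$ of the balls. For $p<\infty$ this
lowers the energy. For $p=\infty$ it gives a minimal partition with an
eigenvalue below $\LL_k$, contrary to Theorem~\ref{thm:EL}.
\end{proof}

\subsection{Balanced systems and reflection}

We consider coefficients for which $|A-I|$, $|\rho-1|$, and the Lipschitz
constants of $A$ and $\rho$ are at most $1/10$. A \emph{balanced system} is a
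family of continuous functions as above that satisfies~\eqref{eq:S} with
$0\le\lambda_i\le\Lambda$, has only finitely many phases in each compact set,
and is stationary in the following sense. With $U=\sum_iu_i$ and
$V=\sum_i\lambda_i1_{\{u_i>0\}}$,
\begin{equation}\label{eq:stat}
 \int\Bigl[(\partial_\xi A+A\dv\xi)\nabla U\cdot\nabla U
 -2A\nabla U\cdot(D\xi)^{\mathsf T}\nabla U-VU^2\dv(\rho\xi)\Bigr]=0
\end{equation}
for every compactly supported smooth vector field $\xi$. By mollification,
Lipschitz fields are allowed as well.

Each $u_i$ solves its equation in its own phase. Testing with
$\eta(u_i-\eps)_+$ and letting $\eps\to0$ gives $e_i(\eta u_i)=0$. Hence
\begin{equation}\label{eq:energy}
 \int A\nabla U\cdot\nabla(\eta U)=\int\rho V\eta U^2 .
\end{equation}
Every sum of components is a subsolution of
$-\dv(A\nabla v)\le2\Lambda v$. It therefore obeys the Caccioppoli inequality
and the local $L^2$--$L^\infty$ bound~\cite[Theorem~8.17]{GT}, with constants
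independent of the number of components.

A system is \emph{$R$-crowded} if every union of $m$ disjoint balls of radius
$R$ meets at least $m$ phases.

If $M$ has a boundary, let $\Mt$ be its double. In collar coordinates the metric
is $dt^2+g_{|t|}$, which is Lipschitz. We extend each $u_i$ by zero and add the
mirror images as $k$ further components. For a torus, put $\Mt=M$. Each point of
$\Mt$ is the center of a chart of radius $ck^{1/d}$ in which the metric $g$ is
Euclidean at the center and has Lipschitz constant $O(k^{-1/d})$. In these
charts we take $A=\sqrt{\det g}\,g^{-1}$ and $\rho=\sqrt{\det g}$.

\begin{lemma}\label{lem:double}
The resulting family is a balanced system in every chart, and it is
$4R_0$-crowded in $\Mt$.
\end{lemma}

\begin{proof}
A ball of radius $4R_0$ contains a ball of radius $R_0$ lying in one copy of
$M$. Crowding thus follows from Lemma~\ref{lem:room}, applied to each copy.
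The $u_i$ are continuous at $\partial M$, since they are bounded by multiples of
the torsion function of $M$.

We next check~\eqref{eq:S} across $\partial M$, with $e_j$ computed on $M$.
Testing with $\eta\min(u_j/\eps,1)$ shows that $e_j(\eta)\le0$ for every
Lipschitz $\eta\ge0$ on $\overline M$. Let $\eta^\pm$ be the restrictions of a
nonnegative test function to the two copies, and let
$\eta^0=\min(\eta^+,\eta^-)$. Then
\begin{multline*}
 e_i(\eta^+)-\sum_{j\ne i}e_j(\eta^+)-\sum_je_j(\eta^-)\\
 =\Bigl(e_i-\sum_{j\ne i}e_j\Bigr)(\eta^+-\eta^0)
 -\sum_je_j(\eta^--\eta^0)-2\sum_{j\ne i}e_j(\eta^0)\ge0,
\end{multline*}
because $\eta^+-\eta^0$ is nonnegative and vanishes on $\partial M$.

For a smooth field $\xi$ on $\overline M$ tangent to $\partial M$, set
\[
 \delta_i(\xi)=\int_M\Bigl[(|\nabla u_i|^2-\lambda_iu_i^2)\dv\xi
 -2D\xi\,\nabla u_i\cdot\nabla u_i\Bigr].
\]
This is $a_i^2$ times the derivative of the Rayleigh quotient of $u_i$ under the
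flow of $\xi$. By minimality, no $\xi$ makes all $\delta_i(\xi)$ negative. By
separation of convex sets, $\sum_ib_i\delta_i=0$ for some nonzero vector $b$.

Let $\xi$ be supported near a point of $\Gamma\setminus\Sigma$ between $D_i$ and
$D_j$, and let $\nu$ be the outer normal of $D_i$. Integration by parts gives
$\delta_j(\xi)=-\delta_i(\xi)=\int_\Gamma|\nabla u_i|^2\xi\cdot\nu$. Hence
$b_i=b_j$. Since $M\setminus\Sigma$ is connected, all $b_i$ coincide, and
$\sum_i\delta_i=0$.

Finally, let $\xi$ be a smooth field in a chart of $\Mt$. On each copy of $M$,
the integrand of~\eqref{eq:stat} is the coordinate form of the integrand of
$\sum_i\delta_i$. The integral is therefore $\sum_i\delta_i(\xi+\xi^*)$, where
$\xi^*$ is the mirror image of $\xi$. The field $\xi+\xi^*$ is tangent to
$\partial M$, so the integral vanishes.
\end{proof}

\section{Compactness without a bound on the number of phases}\label{sec:compact}

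\subsection{The frequency function}

\begin{lemma}\label{lem:frequency}
There are $r_0\in(0,1/8)$ and $C$, depending only on $d$ and $\Lambda$, with the
following property. If a balanced system in $B_1$ satisfies
$0<\sup_{B_1}U\le K\sup_{B_{r_0}}U$, then
\[
 \sup_{B_{2r}}U\le(2K)^C\sup_{B_r}U,\qquad0<r\le r_0 .
\]
\end{lemma}

\begin{proof}
After a linear change of variables close to the identity, $A(0)=I$. Put
$\nu=x/|x|$, $\mu=A\nu\cdot\nu$, and $U_\nu=A\nabla U\cdot\nu$. Define
\[
 H=\int_{\partial B_r}\mu U^2,\qquad
 D=\int_{B_r}A\nabla U\cdot\nabla U,\qquad
 E=D-\int_{B_r}\rho VU^2 .
\]
By~\eqref{eq:energy}, $E=\int_{\partial B_r}UU_\nu$ for almost every $r$. Also
$\int_{B_r}U^2\le C(rH+r^2D)$. We take $r\le r_1$, with $r_1$ small, so that
$D\le2E+CrH$. The divergence theorem gives
\begin{equation}\label{eq:Hprime}
 H'=\frac{d-1}rH+2E+O(H).
\end{equation}
In particular $e^{Cr}r^{1-d}H$ is nondecreasing. With the local
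$L^2$--$L^\infty$ bound this yields
\begin{equation}\label{eq:Hsup}
 c\sup_{B_{r/2}}U^2\le r^{1-d}H(r)\le C\sup_{B_r}U^2 .
\end{equation}

The field $\xi=Ax/\mu$ satisfies $\xi\cdot\nu=|x|$ and $D\xi=I+O(|x|)$. Using it
in~\eqref{eq:stat} with radial cutoffs, we obtain
\[
 E'=\frac{d-2}rE+2\int_{\partial B_r}\frac{U_\nu^2}\mu+O(D+H).
\]
Where $H>0$, put $N=1+rE/H\ge1/2$. The Cauchy--Schwarz inequality gives
$N'\ge-CN$, and~\eqref{eq:Hprime} reads
\[
 r\frac d{dr}\log(r^{1-d}H)=2(N-1)+O(r).
\]
Set $r_0=r_1/100$. Integration over $(r_1/2,r_1)$, together
with~\eqref{eq:Hsup}, shows that $N(r_1/2)\le C\log(2K)$. The same bound, with a
larger $C$, then holds for all smaller radii, and $H$ stays positive. A second
integration and~\eqref{eq:Hsup} finish the proof.
\end{proof}

\subsection{Removal of small phases}

\begin{lemma}\label{lem:local}
Let $R,K\ge1$. Suppose that a balanced system in $B_{R+3}$ satisfies $U\le K$
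and $\sup_{B_R}U\ge1$. The following hold with positive constants depending only
on $d$, $\Lambda$, $R$, and $K$.
\begin{enumerate}
\item\label{it:l1} For $x\in B_{R+1}$ and $r\le1$, we have
$\sup_{B_r(x)}U\ge cr^\beta$ and $\sup_{B_{2r}(x)}U\le C\sup_{B_r(x)}U$.
\item\label{it:l2} For each $s\in(0,1]$ there is $\eps>0$ such that
$\sup_{B_s(x)}u_i>\eps$ whenever $x\in B_R$ and $u_i(x)>0$.
\item\label{it:l3} At most $C$ phases meet $B_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:frequency}, a lower bound for $\sup U$ on $B_{r_0}(x)$ gives
one on $B_{r_0/2}(x)$, and hence on $B_{r_0}(x')$ when $|x-x'|\le r_0/2$. A
chain of balls gives a uniform lower bound for all $x\in B_{R+1}$. Another
application of the lemma proves item~\ref{it:l1}.

Suppose that $B_{4r}(z)\subset B_{R+1}$ and that $u_i\le m\le\frac12cr^\beta$ on
this ball. The subsolution $v=U-u_i$ then satisfies
\[
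 \sup_{B_r(z)}v=\sup_{B_r(z)}U\ge C^{-1}\sup_{B_{2r}(z)}v .
\]
By the local $L^2$--$L^\infty$ bound, $v$ is positive on a fixed fraction of
$B_{2r}(z)$. On that set $u_i=0$. The weak Harnack
inequality~\cite[Theorem~8.18]{GT}, applied to $m-u_i$, gives
$m\le C(m-u_i(z)+r^2m)$. Thus, if $r$ is small,
\begin{equation}\label{eq:drop}
 u_i(z)\le\theta m
\end{equation}
with a constant $\theta<1$.

Now suppose that $u_i\le\eps$ on $B_s(x)$. Put $m_n=\theta^n\eps$, and define
$t_n$ by $ct_n^\beta=2m_n$. For small $\eps$ we have $4\sum_nt_n<s$.
By~\eqref{eq:drop} and induction, $u_i\le m_n$ on the ball about $x$ of radius
$s-4\sum_{j<n}t_j$. Hence $u_i(x)=0$, which proves item~\ref{it:l2}.

By item~\ref{it:l2} and the local $L^2$--$L^\infty$ bound, each phase meeting
$B_R$ contributes a fixed amount to $\int_{B_{R+2}}U^2$. This proves
item~\ref{it:l3}.
\end{proof}

\begin{proposition}\label{prop:compact}
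Let $u^n$ be balanced systems in balls exhausting $\R^d$. Suppose that
$A_n\to I$ and $\rho_n\to1$ locally in the Lipschitz norm, that the $U^n$ are
locally uniformly bounded, and that their suprema on some fixed ball are bounded
away from zero. After relabeling, a subsequence converges locally uniformly and
in $H^1_{\mathrm{loc}}$ to a nonzero Euclidean balanced system $u$ on $\R^d$.

If $K$ is a compact subset of an open set $O$ and $n$ is large, then
\begin{equation}\label{eq:persist}
 u_i^n\not\equiv0\text{ on }K\quad\Longrightarrow\quad
 u_i\not\equiv0\text{ on }O\qquad\text{for every }i.
\end{equation}
In particular, a limit of $R$-crowded systems is $(R+1)$-crowded.
\end{proposition}

\begin{proof}
Number the phases by their distance from the origin, adding zero components if
necessary. By Lemma~\ref{lem:local}, only a bounded set of indices occurs in any
fixed ball. The Caccioppoli inequality and a diagonal argument give
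$\lambda_i^n\to\lambda_i$ and $u_i^n\to u_i$, weakly in $H^1_{\mathrm{loc}}$ and
strongly in $L^2_{\mathrm{loc}}$. The limit is nonzero by the local
$L^2$--$L^\infty$ bound. It has disjoint phases and satisfies~\eqref{eq:S}, so
it is continuous by Theorem~\ref{thm:reg}.

The identity $e_i(\eta u_i)=0$ holds for $u^n$ and for $u$. It implies
convergence of the local energies, and hence strong $H^1_{\mathrm{loc}}$
convergence. Therefore~\eqref{eq:stat} passes to the limit.

For uniform convergence, fix $x$ and $\eps>0$. The function
$(u_i^n-u_i(x)-\eps)_+$ is a subsolution with bounded right-hand side, and it
tends to zero in $L^2(B_r(x))$ if $r$ is small. Its supremum on $B_{r/2}(x)$ is
thus at most $Cr^2+o(1)$. If $u_i(x)>0$, the same argument applies to
$(u_i(x)-\eps-u_i^n+\sum_{j\ne i}u_j^n)_+$, by~\eqref{eq:S}. These two bounds
prove locally uniform convergence. Finally, \eqref{eq:persist} follows from
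item~\ref{it:l2} of Lemma~\ref{lem:local}.
\end{proof}

\section{A Liouville theorem and the doubling estimate}\label{sec:liouville}

\begin{proposition}\label{prop:liouville}
No nonzero Euclidean balanced system on $\R^d$ is both $R$-crowded for some $R$
and bounded by $U\le e^{x_1}$.
\end{proposition}

\begin{proof}
Suppose that $u$ is such a system. For $0<\delta\le1/2$, put
$\eta=e^{-\delta|x|}$ and $w=\eta e^{-2x_1}$. By the Caccioppoli inequality,
$w(U^2+|\nabla U|^2)$ is integrable. We may therefore use $\xi=(w,0,\dots,0)$
in~\eqref{eq:stat} and the test function $w$ in~\eqref{eq:energy}. Together with
$\int\partial_1(wU^2)=0$, this gives
\begin{align*}
 \int\bigl[(|\nabla U|^2-VU^2)\,\partial_1w
   -2\,\partial_1U\,\nabla U\cdot\nabla w\bigr]&=0,\\
 \int\bigl[(|\nabla U|^2-VU^2)\,w+U\nabla U\cdot\nabla w\bigr]&=0,\\
 \int\bigl[U^2\partial_1w+2wU\partial_1U\bigr]&=0 .
\end{align*}
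Add twice the second identity to the first and subtract twice the third. The
terms without a derivative of $\eta$ add up to $4w(\partial_1U-U)^2$. The second
identity also gives $\int w|\nabla U|^2\le C\int wU^2$. Since
$|\nabla\eta|=\delta\eta$, the function $v=e^{-x_1}U$ satisfies
\[
 \int\eta\,(\partial_1v)^2\le C\delta\int\eta v^2 ,
\]
with $C$ independent of $\delta$.

We next localize this inequality. Set
\[
 G(y)=\int\bigl(v^2+\delta^{-1}(\partial_1v)^2\bigr)e^{-|x-y|}\,dx>0 .
\]
Since $\int e^{-|x-y|}\eta(y)\,dy\le C\eta(x)$, we have
\[
 \int\eta G\le C\int\eta v^2\le C'\int\eta(y)\int_{B_1(y)}v^2\,dx\,dy .
\]
Hence $G(y_\delta)\le C'\int_{B_1(y_\delta)}v^2$ at some point $y_\delta$.

Translate $y_\delta$ to the origin, and multiply the system by a constant so
that $\|U^\delta\|_{L^2(B_1)}=1$. On every fixed ball, $U^\delta$ is uniformly
bounded and $\partial_1U^\delta-U^\delta\to0$ in $L^2$ as $\delta\to0$.
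Proposition~\ref{prop:compact} gives an $(R+1)$-crowded limit with
$\partial_1U=U$. Each line parallel to the first axis then lies in the zero set
or in a single phase. The infinite tube of radius $R+1$ about that axis
therefore meets only finitely many phases. It contains infinitely many disjoint
balls of radius $R+1$, which is a contradiction.
\end{proof}

We return to minimal partitions. Balls and distances now refer to $\Mt$.

\begin{proposition}\label{prop:growth}
There is a constant $R_1$ such that, for large $k$,
\begin{equation}\label{eq:growth}
 U(y)\le e^{\dist(x,y)}\sup_{B_{R_1}(x)}U,\qquad x,y\in\Mt .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to show that every maximum point of $Ue^{-\dist(x,\cdot)}$ lies in
$B_{R_1}(x)$. Otherwise there are minimal partitions with $k_n\to\infty$, points
$x_n$, and maximum points $y_n$ with $\dist(x_n,y_n)\to\infty$. Work in the
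chart centered at $y_n$, and normalize $U^n(y_n)=1$. Then
\[
 \log U^n(z)\le\dist(x_n,z)-\dist(x_n,y_n)\le\dist(y_n,z).
\]
By Lemma~\ref{lem:double} and Proposition~\ref{prop:compact}, a subsequence
converges to a nonzero crowded system on $\R^d$.

Let $\gamma_n$ be a shortest path from $y_n$ to $x_n$, with unit speed. A
subsequence converges to a Euclidean ray. After a rotation, this ray is
$t\mapsto(-t,0,\dots,0)$. For fixed $t$,
\[
 \dist(x_n,z)-\dist(x_n,y_n)\le\dist(\gamma_n(t),z)-t
 \longrightarrow|z+(t,0,\dots,0)|-t .
\]
Letting $t\to\infty$ gives $U(z)\le e^{z_1}$ for the limit. This contradicts
Proposition~\ref{prop:liouville}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
By~\eqref{eq:growth}, Lemma~\ref{lem:local} applies in every chart, after
normalization, with uniform constants. Its first item and~\eqref{eq:growth} give
\begin{equation}\label{eq:doubling}
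 \sup_{B_{Rr}(x)}U\le C_R\sup_{B_r(x)}U,
 \qquad x\in\Mt,\quad r\le1,\quad R\ge1 .
\end{equation}
The function $U$ is even under the reflection, and intrinsic and Euclidean
distances in $\overline M$ are comparable. The theorem follows.
\end{proof}

\section{The geometry of the cells and of the interface}\label{sec:geometry}

Consider minimal partitions with $k_n\to\infty$, points $x_n\in\Mt$, and radii
$r_n\le1$. Dilate the chart at $x_n$ by $1/r_n$, and divide the system by
$\sup_{B_{r_n}(x_n)}U$. By~\eqref{eq:doubling},
Proposition~\ref{prop:compact} applies to every such \emph{blow-up sequence}.

\subsection{Local finiteness and inscribed balls}

Item~\ref{it:finite} of Theorem~\ref{thm:main} follows from
Lemma~\ref{lem:local} and~\eqref{eq:doubling}. If item~\ref{it:ball} failed, we
could take a blow-up sequence with $r_n=1$ at points $x_n\in D_{i_n}$ for which
the inradius of $D_{i_n}\cap B_1(x_n)$ tends to zero. By~\eqref{eq:persist}, the
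corresponding limit component is positive somewhere in $B_{1/2}$. Uniform
convergence then gives an inscribed ball of fixed radius, a contradiction.

\subsection{The measure of the interface}

Let $Z=\{U=0\}\subset\Mt$. This set contains $\Gamma$.

\begin{lemma}\label{lem:cover}
For large $k$, $x\in\Mt$, and $r\le1$, there are finitely many balls
$B_{s_j}(x_j)$ such that
\[
 \sum_js_j^{d-1}\le\tfrac12r^{d-1},\qquad
 \Hd\Bigl(Z\cap B_r(x)\setminus\bigcup_jB_{s_j}(x_j)\Bigr)\le Cr^{d-1}.
\]
\end{lemma}

\begin{proof}
Otherwise the statement fails with $C=n$ along a blow-up sequence $u^n\to u$.
Let $\Sigma$ be the singular set of $u$ given by Theorem~\ref{thm:reg}. Cover
$\Sigma\cap\overline B_2$ by finitely many open balls with
$\sum_j(2s_j)^{d-1}\le1/2$. Let $K$ be the remaining compact part of
$\overline B_2$.

Near a point of $K$ where $U>0$, the function $U^n$ has no zeros for large $n$.
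Near any other point of $K$, only two components $u_i$ and $u_j$ are present,
and $\nabla(u_i-u_j)\ne0$. By~\eqref{eq:persist}, only the same two components
of $u^n$ are present in a smaller neighborhood. There, \eqref{eq:S} shows that
$w^n=u_i^n-u_j^n$ solves
\[
 -\dv(A_n\nabla w^n)=\rho_n(\lambda_i^nw_+^n-\lambda_j^nw_-^n).
\]
Thus $w^n$ is bounded in $C^{1,1/2}$ and converges in $C^1$. Near the point, its
zero set is a graph of bounded slope. Finitely many of these neighborhoods cover
$K$, so $\Hd(K\cap\{U^n=0\})$ is bounded.

For large $n$, the chosen balls lie in the concentric metric balls of radii
$2s_j$. This contradicts the choice of the sequence.
\end{proof}

Apply the lemma to $B_r(x)$, then to each ball $B_{s_j}(x_j)$, and so on. In
generation $m$, the sum of the $(d-1)$th powers of the radii is at most
$2^{-m}r^{d-1}$. The points covered in every generation thus form an $\Hd$-null
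set. Summing over the generations gives
\[
 \Hd(Z\cap B_r(x))\le2Cr^{d-1},\qquad r\le1 .
\]
A covering by unit balls proves the upper bound in item~\ref{it:yau}.

For the lower bound, let $B\subset M$ be a ball of radius $2R_0+1$. By
Lemma~\ref{lem:room}, the concentric ball of radius $2R_0$ meets two cells. By
item~\ref{it:ball}, each of them contains a ball of radius $c$ inside $B$. Every
segment joining these two balls crosses $\Gamma$, so projection gives
$\Hd(\Gamma\cap B)\ge c'$. For $C\le r\le\diam M$, the set $M\cap B_r(x)$
contains at least $cr^d$ disjoint balls such as $B$. This proves
item~\ref{it:yau}.

\subsection{Diameters}

Cover $M$ by $Ck$ unit balls. A cell is connected, so it meets at least
$\frac12\diam D_i$ of them. Item~\ref{it:finite} gives
$\sum_i\diam D_i\le Ck$.

Now let $p<\infty$. We normalize $\int u_i^2=\lambda_i^{p-1}$, which lies
between two positive constants. Let $B\subset B'\subset M$ be concentric balls
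of radii $2R_0$ and $2R_0+1$, and put $\eps=\int_{B'}U^2$. We claim that
$\eps\ge c$.

Suppose that $\eps$ is small. Multiply all $u_i$ by a cutoff that vanishes on
$B$ and equals one outside $B'$. By~\eqref{eq:IMS}, removing $\overline B$ from
the cells raises $\lambda_i$ by at most $C\int_{B'}u_i^2$. It therefore raises
$\sum_i\lambda_i^p$ by at most $C\eps$. Replacing one cell by $B$ then lowers
the sum by a fixed amount, since the eigenvalue of $B$ is less than
$\frac14\min_i\lambda_i$. This contradicts minimality and proves the claim.

Every point of $M$ is within a fixed distance of such a ball $B'$.
By~\eqref{eq:doubling}, $\sup_{B_1(x)}U\ge c$ for all $x$. Item~\ref{it:l2} of
Lemma~\ref{lem:local} and the local $L^2$--$L^\infty$ bound now give
\[
 \int_{B_2(x)}u_i^2\ge c,\qquad x\in D_i .
\]
Since $D_i$ is connected and $\int u_i^2\le C$, its diameter is bounded.
Item~\ref{it:finite} then bounds the number of its neighbors. This completes the
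proof of Theorem~\ref{thm:main}.

\section{The Weyl law and equidistribution}\label{sec:weyl}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
By scaling, we take $\lambda=1$. Write $\NN(O)=\NN(O,1)$ and
$b(O)=|\partial_1O|$. The set $\partial O$ can be covered by $Cb(O)$ unit balls.
The function $\NN$ is superadditive on disjoint sets, and $\NN(O)\le C|O|$ by
the Faber--Krahn inequality. For cubes $Q_L$ of side $L$, it follows that
\[
 \varrho=\lim_{L\to\infty}L^{-d}\NN(Q_L)=\sup_LL^{-d}\NN(Q_L)
\]
exists and is positive and finite.

Let $k=\NN(Q_L)$, and take an $\infty$-minimal $k$-partition of the torus
$\R^d/L\mathbb Z^d$. Its eigenvalues are at most $1$. Since $k\asymp L^d$,
Theorem~\ref{thm:main} for the unit torus shows that, for large $L$, every unit
ball meets at most $C(d)$ cells. Mark one point in each cell. By averaging, some
translate of $O$ contains at least $kL^{-d}|O|$ marked points. The corresponding
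cells either lie in that translate or meet its boundary. Letting $L\to\infty$,
we obtain
\begin{equation}\label{eq:lower}
 \NN(O)\ge\varrho|O|-Cb(O).
\end{equation}

For the upper bound, place $\overline O$ inside a cube $Q_l$. Repeat it
periodically in $Q_{ml}$, and let $O'$ be the complement of the $m^d$ copies.
Then
\[
 m^d\NN(O)+\NN(O')\le\varrho(ml)^d .
\]
We have $|O'|\ge(ml)^d-m^d(|O|+b(O))$ and $b(O')\le m^db(O)+o(m^d)$.
Applying~\eqref{eq:lower} to $O'$ and letting $m\to\infty$
proves~\eqref{eq:weyl}. The expansion of $\LL_k(\Omega)$ follows, because
$\LL_k(\Omega)=\inf\{\lambda\colon\NN(\Omega,\lambda)\ge k\}$.

Finally, consider an $\infty$-minimal partition of $M$ with $\LL_k=1$. Let $m_0$
cells be contained in $O$, and let $m_1$ cells meet $O$. Clearly
$m_0\le\NN(O)$, and Theorem~\ref{thm:main} gives $m_1-m_0\le Cb(O)$. Suppose
that $m_1<\NN(O)$. We can then replace these $m_1$ cells by subsets of $O$ with
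eigenvalue at most $1$, and leave an open set unused. The resulting partition is
minimal, and all its ground states vanish on that set. This contradicts
Theorems~\ref{thm:reg} and~\ref{thm:EL}. Hence $m_0\le\NN(O)\le m_1$, and the
last assertion follows.
\end{proof}

\section{Triple junctions in the plane}\label{sec:triple}

Let $d=2$ and $p=\infty$, and dilate $M$ so that $\LL_k=2$. By~\cite{HHT}, the
interface consists of smooth arcs meeting at isolated junctions $z$, of valences
$\nu_z\ge3$. Away from the junctions, the functions $\pm u_i$ fit together
locally to a solution $w$ of $\Delta w+2w=0$. It is defined up to sign, and
$(w,\nabla w)\ne0$. At a junction, the Fourier--Bessel expansion on the double
cover gives
\begin{equation}\label{eq:junction}
 w=r^{\nu_z/2}g(r,\theta),\qquad
 g(0,\theta)=c\cos\bigl(\nu_z(\theta-\theta_0)/2\bigr),\quad c\ne0,
\end{equation}
with $g$ smooth up to $r=0$. We compare $w$ with the square pattern
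$\cos x_1\cos x_2$ by means of a divergence identity.

\subsection{The Gauss map}

We identify vector fields with one-forms and two-forms with functions, so that
$\dv=d*$. Set
\[
 P=w^2+|\nabla w|^2,\qquad n=(s,\tau)=\frac{(w,\nabla w)}{\sqrt P}\in\mathbb S^2,
 \qquad\ell=d\log P,\qquad\alpha=\tfrac12\ell+s\tau .
\]
Write $n=(n_0,n_1,n_2)$. The equation for $w$ gives
\begin{gather}
 \Delta n+\ell\cdot\nabla n=-|dn|^2n,\qquad
 \Delta\log P=2|dn|^2-\tfrac12|\ell|^2-4,\label{eq:harm}\\
 ds=\tau-\tfrac12s\ell,\qquad
 *\alpha=n_2\,dn_1-n_1\,dn_2,\qquad
 \dv\tau=-2s-\tfrac12\ell\cdot\tau .\label{eq:first}
\end{gather}
By~\eqref{eq:first}, $dn=0$ would force $\tau=0$ and then $s=0$, which is
impossible. Let $\sigma>0$ be the larger singular value of $dn$. Write the
Jacobian of $n$ as $J=\kappa\sigma^2$, where $|\kappa|\le1$. We abbreviate
\[
 S=1-s^2,\qquad Q=1+s^2,\qquad q=1+\kappa^2 .
\]

Where $|\kappa|<1$, choose locally a positive orthonormal frame $(n,f_1,f_2)$
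such that
\[
 dn=\vartheta f_1+\kappa\vartheta^*f_2,\qquad
 \vartheta=\sigma(\cos\varphi\,dx_1+\sin\varphi\,dx_2),\qquad
 \vartheta^*=*\vartheta .
\]
Put $\omega=df_1\cdot f_2$. For one-forms, subscripts denote components in the
basis $(\vartheta,\vartheta^*)$, and
$d\kappa=\kappa_1\vartheta+\kappa_2\vartheta^*$. The structure equations of the
frame and~\eqref{eq:harm} give $d\omega=-J$ and
\begin{align*}
 d\vartheta&=\kappa\omega_1\sigma^2,&
 d(\kappa\vartheta^*)&=\omega_2\sigma^2,\\
 d\vartheta^*&=(\kappa\omega_2-\ell_1)\sigma^2,&
 d(\kappa\vartheta)&=(\omega_1+\kappa\ell_2)\sigma^2 .
\end{align*}
Solving for $\omega$ and $d\varphi$, we find
\begin{equation}\label{eq:omega}
 (1-\kappa^2)\omega=*d\kappa-\kappa(\ell_2\vartheta+\ell_1\vartheta^*),\qquad
 d\varphi=\kappa\omega-\ell_1\vartheta^*-*d\log\sigma .
\end{equation}

Write $(1,0,0)=sn+af_1+bf_2$, so that $a^2+b^2=S$. Then
$ds=a\vartheta+\kappa b\vartheta^*$ and $\alpha=\kappa a\vartheta+b\vartheta^*$.
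Since $Q\tau=ds+s\alpha$ and $\frac12Q\ell=\alpha-s\,ds$, we obtain
\begin{equation}\label{eq:components}
 Q\tau=a(1+s\kappa)\vartheta+b(\kappa+s)\vartheta^*,\qquad
 \tfrac12Q\ell=a(\kappa-s)\vartheta+b(1-s\kappa)\vartheta^* .
\end{equation}
In particular $|\ell|\le2|dn|$. Put $\zeta=a^2(1-\kappa^2)$. On the dense set
where $S>0$, and hence by continuity, the relation $|\tau|^2=S$ gives
\begin{equation}\label{eq:area}
 Q^2\sigma^{-2}=(\kappa+s)^2+\zeta\le(1+s\kappa)^2 .
\end{equation}

The set $\{|\kappa|=1\}$ is null. Indeed, it is the zero set of the analytic
function $|dn|^4-4J^2$. If it contained an open set, then \eqref{eq:omega} would
hold there for any frame and would give $\ell=0$. Then \eqref{eq:components}
would give $\nabla w\equiv0$, which is impossible. It follows
from~\eqref{eq:area} that $\sigma\ge1/2$ everywhere.

\subsection{The divergence identity}

Define
\[
 F(\kappa)=\frac\kappa2+\frac\kappa q-\arctan\kappa,\qquad
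 \psi(s)=\frac1Q+\frac{s\arctan s-\pi/4}S,\qquad
 \gamma(s)=\arctan s+\frac sQ .
\]
These functions are smooth on $[-1,1]$, and
\[
 F'=\frac{(1-\kappa^2)^2}{2q^2},\qquad
 (S\psi)'=\gamma-\frac{4s}{Q^2},\qquad
 F(1)=\psi(0)=1-\frac\pi4 .
\]
Consider the one-form
\[
 \beta=F(\kappa)\,\omega-F(1)\,d\varphi
 +*\Bigl(\psi(s)\,\alpha-\frac\kappa q\,\tau-\frac s{2Q}\,ds\Bigr).
\]
It does not depend on the choice of frame. Changing the sign of $w$ changes the
signs of $s$, $\tau$, $\kappa$, $\omega$, and $J$. Hence $\beta$ and
$\gamma(s)J$ are globally defined.

\begin{proposition}\label{prop:identity}
In the sense of distributions on $M$,
\[
 1+d\beta\ge2\bigl(\gamma(s)J\bigr)_++\pi F(1)\sum_z(\nu_z-4)\delta_z .
\]
\end{proposition}

\begin{proof}
First assume $|\kappa|<1$. From the formulas above,
\begin{gather*}
 \tfrac12Q^2\ell\cdot\tau
 =\sigma^2\bigl(\kappa S^2+sS(1-\kappa^2)-2s\zeta\bigr),\qquad
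 |ds|^2=\sigma^2(\kappa^2S+\zeta),\\
 ds\cdot\alpha=SJ,\qquad\dv\alpha=-2sJ,\qquad
 \Delta s=-sq\sigma^2-\ell\cdot ds .
\end{gather*}
With~\eqref{eq:first}, \eqref{eq:omega}, and~\eqref{eq:area}, these give
\begin{align*}
 \sigma^{-2}d(F\omega)&=\frac{1-\kappa^2}{2q^2}
 \bigl(\kappa_1^2+\kappa_2^2-\kappa\ell_1\kappa_1+\kappa\ell_2\kappa_2\bigr)
 -\kappa F,\\
 \sigma^{-2}\dv\Bigl(\frac\kappa q\tau\Bigr)
 &=\frac{1-\kappa^2}{q^2}(\kappa_1\tau_1+\kappa_2\tau_2)
 -\frac{\kappa^2}q-\frac{s\kappa}Q,\\
 \sigma^{-2}\dv\Bigl(\frac s{2Q}ds\Bigr)
 &=\frac{\kappa^2S+\zeta-s^2q}{2Q}-\frac{s\kappa S}{Q^2},\\
 \sigma^{-2}\dv(\psi\alpha)&=\kappa\gamma-\frac{4s\kappa}{Q^2}.
\end{align*}
By~\eqref{eq:components}, $\kappa\ell_1+2\tau_1=2aq/Q$ and
$2\tau_2-\kappa\ell_2=2sbq/Q$. We complete the squares in $\kappa_1$ and
$\kappa_2$, use $(1-\kappa^2)(a^2+s^2b^2)=S(s^2(1-\kappa^2)+\zeta)$, and add
$\sigma^{-2}$ from~\eqref{eq:area}. The terms containing $\zeta$ cancel, and we
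are left with
\[
 \frac{1+d\beta}{\sigma^2}
 =\frac{1-\kappa^2}2\biggl[\Bigl(\frac{\kappa_1}q-\frac aQ\Bigr)^2
 +\Bigl(\frac{\kappa_2}q-\frac{sb}Q\Bigr)^2\biggr]
 +\frac{s^2}Q+\kappa\arctan\kappa+\gamma(s)\kappa .
\]
The convex function $\kappa\arctan\kappa$ lies above its tangents at $\pm s$,
which are $\pm\gamma(s)\kappa-s^2/Q$. Hence $1+d\beta\ge2(\gamma J)_+$ almost
everywhere.

No singular term arises on $\{|\kappa|=1\}$. By changing the sign of $w$, it
suffices to consider a point with $\kappa=1$. Near it, the isometric factor in
the polar decomposition of $dn$ is smooth. The form $\omega-d\varphi$ is the
connection form of the image of the constant frame under this isometry, so it is
smooth. The function $\kappa$ is locally Lipschitz. By~\eqref{eq:omega}, the
form $(F(\kappa)-F(1))\omega$ is $O((1-\kappa)^2)$ and has bounded differential.
Cutting it off at the level $1-\kappa\sim\eps$ thus causes an error $O(\eps)$.

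At a junction, \eqref{eq:junction} shows that $n$ is smooth in $(r,\theta)$ up to
$r=0$. There it runs along the equator with speed $\nu_z/2-1$. The frame is
therefore smooth in $(r,\theta)$, and
\[
 s,\kappa=O(r),\qquad\varphi=\theta\pm\frac\pi2+O(r),\qquad
 *\alpha=\Bigl(\frac{\nu_z}2-1\Bigr)d\theta+O(1).
\]
Consequently $\beta=O(1/r)$, and its integral over a small circle tends to
$2\pi F(1)(\nu_z/2-2)$. This is the stated point mass.
\end{proof}

\subsection{Localization and counting}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
We may assume that $k$ is large. We first show that
\begin{equation}\label{eq:sigma}
 \int_{B_1(x)}\sigma\le C\qquad\text{whenever }B_4(x)\subset M .
\end{equation}
By~\eqref{eq:harm} and $|\ell|\le2|dn|$, we have $\Delta\log P\ge-4$, and hence
$\Delta P\ge-4P$. Both inequalities extend across the junctions, because $P$ is
locally bounded. Normalize $\sup_{B_4(x)}U=1$. The Caccioppoli inequality and
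the subsolution bound give $P\le C$ on $B_3(x)$. By~\eqref{eq:doubling},
$\sup_{B_1(x)}P\ge c$. The standard estimates for subharmonic functions now
bound the integrals of $|\ell|$ and of $\Delta\log P+4$ over $B_1(x)$.
By~\eqref{eq:harm}, $\sigma\le1+|\ell|+(\Delta\log P+4)$, which
proves~\eqref{eq:sigma}.

Let $G$ be a primitive of the bounded function
$(F(\kappa)-F(1)\kappa)/(1-\kappa^2)$. By~\eqref{eq:omega},
\[
 \beta=*d\Psi+O(\sigma),\qquad\Psi=G(\kappa)+F(1)\log\sigma=O(\sigma).
\]
Choose a cutoff $0\le\eta\le1$ with bounded first and second derivatives. Let it
vanish within distance $5$ of $\partial M$ and equal one beyond distance $6$.
The transition strip has length $O(\sqrt k)$. Integrating the term $*d\Psi$ by
parts and using~\eqref{eq:sigma}, we get $|\int d\eta\wedge\beta|\le C\sqrt k$.
Proposition~\ref{prop:identity} therefore gives
\begin{equation}\label{eq:tested}
 |M|\ge2\int\eta\,(\gamma J)_+-\pi F(1)\,T-C\sqrt k .
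\end{equation}

By Theorem~\ref{thm:main}, $\eta=1$ on all but $O(\sqrt k)$ cells. In a cell
$D_i$, take $w=u_i$. Then $J=s^3\det D^2\log w$. For every $y\in\R^2$, the
function $we^{-y\cdot x}$ has a maximum in $D_i$. At that point
$\nabla\log w=y$ and $J\ge0$. Thus $n$ maps $D_i\cap\{J\ge0\}$ onto the open
upper hemisphere, and the area formula gives
\[
 2\int_{D_i}(\gamma J)_+\ge4\pi\int_0^1\gamma(s)\,ds=\pi^2 .
\]
Insert this in~\eqref{eq:tested}. In the original scale, the left-hand side is
$\frac12|M|\LL_k(M)$, so the stated inequality follows.

A hexagonal tiling gives $|M|\LL_k(M)\le\lambda_{\mathrm{hex}}k+O(\sqrt k)$.
The last assertion follows from
\[
 \frac{2\pi^2-\lambda_{\mathrm{hex}}}{\frac\pi2(4-\pi)}=0.852\ldots\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACO}
G.~Alberti, R.~Choksi, and F.~Otto, \emph{Uniform energy distribution for an
isoperimetric problem with long-range interactions}, J. Amer. Math. Soc.
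\textbf{22} (2009), 569--605.

\bibitem{BH}
P.~B\'erard and B.~Helffer, \emph{Remarks on the boundary set of spectral
equipartitions}, Philos. Trans. R. Soc. A \textbf{372} (2014).

\bibitem{BFVV}
D.~Bucur, I.~Fragal\`a, B.~Velichkov, and G.~Verzini, \emph{On the honeycomb
conjecture for a class of minimal convex partitions}, Trans. Amer. Math. Soc.
\textbf{370} (2018), 7149--7179.

\bibitem{Cabre}
X.~Cabr\'e, \emph{Isoperimetric, Sobolev, and eigenvalue inequalities via the
Alexandroff--Bakelman--Pucci method: a survey}, arXiv:1507.04563.

\bibitem{CKL}
L.~A. Caffarelli, A.~L. Karakhanyan, and F.-H. Lin, \emph{The geometry of
solutions to a segregation problem for nondivergence systems}, J. Fixed Point
Theory Appl. \textbf{5} (2009), 319--351.

\bibitem{CL}
L.~A. Caffarelli and F.-H. Lin, \emph{An optimal partition problem for
eigenvalues}, J. Sci. Comput. \textbf{31} (2007), 5--18.

\bibitem{Cen}
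Y.~Cen, \emph{Boundary remainders and optimal convergence rates for planar
spectral partitions}, arXiv:2611.26638.

\bibitem{CTVfucik}
M.~Conti, S.~Terracini, and G.~Verzini, \emph{On a class of optimal partition
problems related to the Fu\v{c}\'{\i}k spectrum and to the monotonicity
formulae}, Calc. Var. Partial Differential Equations \textbf{22} (2005), 45--72.

\bibitem{CTVseg}
M.~Conti, S.~Terracini, and G.~Verzini, \emph{A variational problem for the
spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J.
\textbf{54} (2005), 779--815.

\bibitem{Dong}
R.-T. Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces},
J. Differential Geom. \textbf{36} (1992), 493--506.

\bibitem{DF}
H.~Donnelly and C.~Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian
manifolds}, Invent. Math. \textbf{93} (1988), 161--183.

\bibitem{GL}
N.~Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational
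integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J.
\textbf{35} (1986), 245--268.

\bibitem{GengLin}
Z.~Geng and F.-H. Lin, \emph{Large $m$ asymptotics for minimal partitions of the
Dirichlet eigenvalue}, Sci. China Math. \textbf{65} (2022), 1--8.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of
second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{HHL}
Q.~Han, R.~Hardt, and F.-H. Lin, \emph{Geometric measure of singular sets of
elliptic equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 1425--1443.

\bibitem{Helffer}
B.~Helffer, \emph{Lower bound for the number of critical points of minimal
spectral $k$-partitions for $k$ large}, Ann. Math. Qu\'ebec \textbf{41} (2017),
111--118.

\bibitem{HH}
B.~Helffer and T.~Hoffmann-Ostenhof, \emph{A review on large $k$ minimal
spectral $k$-partitions and Pleijel's theorem}, arXiv:1509.04501.

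\bibitem{HHT}
B.~Helffer, T.~Hoffmann-Ostenhof, and S.~Terracini, \emph{Nodal domains and
spectral minimal partitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
\textbf{26} (2009), 101--138.

\bibitem{Li}
Y.~Li, \emph{A proof of the polygonal Faber--Krahn inequality},
arXiv:2611.27968.

\bibitem{Logunov}
A.~Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper
estimates of the Hausdorff measure}, Ann. of Math. (2) \textbf{187} (2018),
221--239.

\bibitem{OpenAI}
OpenAI, \emph{Sharp nodal length on smooth surfaces} and \emph{Smooth
counterexamples to Yau's nodal upper bound in dimensions three and four},
preprints, 2026, \texttt{github.com/openai/math}.

\bibitem{Sun}
X.~Sun, \emph{Regularity of harmonic maps to trees}, Amer. J. Math.
\textbf{125} (2003), 737--771.

\bibitem{Sundqvist}
M.~Sundqvist, \emph{The Y-partition is the optimal three-partition for the disc
and the harmonic oscillator}, arXiv:2609.21964.

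\bibitem{TT}
H.~Tavares and S.~Terracini, \emph{Regularity of the nodal set of segregated
critical configurations under a weak reflection law}, Calc. Var. Partial
Differential Equations \textbf{45} (2012), 273--317.

\end{thebibliography}

\end{document}
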